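# Flow sparsifiers of quality $\widetilde O(\log^{6/7}k)$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G=(V,E)$ be an undirected graph with capacities $c_e>0$ and a set $K$ of $k$ terminals. A capacitated graph $H$ on the vertex set $K$ is a *flow sparsifier of quality $q$* if

- every multicommodity demand on $K$ that is routable in $G$ is routable in $H$, and
- every demand routable in $H$ is routable in $G$ with congestion $q$.

**Previous results.** Following Moitra [Mo09], Leighton and Moitra [LM10] proved that quality $O(\log k/\log\log k)$ is always possible. Englert, Gupta, Krauthgamer, Räcke, Talgam-Cohen and Talwar [EGK+, Theorem 3.6] achieved this bound in polynomial time, as did [CLLM10] and [MM16] independently. To my knowledge it has not been improved since 2010, even existentially. The best lower bound is $\Omega(\sqrt{\log k/\log\log k})$ [MM16].

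For the weaker notion of a *cut* sparsifier, which only has to preserve minimum cuts between bipartitions of $K$, Naor [Na26] recently proved that quality $O(\sqrt{\log k})$ is possible.

**New results.**

> **Theorem 1.** Every graph with $k$ terminals has a flow sparsifier of quality
> $$O\big((\log k)^{6/7}\log\log k\big).$$
> It can be computed in time $2^{O(k^2\log k)}$ times a polynomial in the input size.

> **Theorem 2.** A flow sparsifier of quality $O\big(\log k/(\log\log k)^2\big)$ can be computed in polynomial time. So can a cut sparsifier of quality $O(\sqrt{\log k})$.

Theorem 1 lowers the exponent of $\log k$. Theorem 2 improves the algorithmic theorem of [EGK+] and makes Naor's bound algorithmic. I do not know whether the bound of Theorem 1 can be reached in polynomial time.

The sparsifiers of [LM10, EGK+] are convex combinations of 0-extensions, and **no sparsifier of that form can achieve Theorem 1**. Chen and Zhu [CZ26, Theorem 1] construct, for every $\varepsilon>0$ and arbitrarily large $k$, 0-extension instances whose optimum exceeds the earthmover relaxation by a factor $\Omega_\varepsilon(\log^{1-\varepsilon}k)$. The gap to the metric relaxation is at least as large. On such an instance, consider a quality-$q$ convex combination of 0-extensions. Its cost under the terminal metric is at least the optimum and at most $q$ times the metric relaxation. Hence $q=\Omega_\varepsilon(\log^{1-\varepsilon}k)$.

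**Outline.** By duality, we must pay simultaneously for many terminal metrics $\delta_i$ whose sum is at most one graph metric. A random localization replaces each $\delta_i$ by an $\ell_\infty$ metric with few coordinates (Section 5). Such a metric has a cheap soft partition whose cells have either small diameter or very small weight (Section 3).

We pay for the first kind of cell by extending a Hilbert-valued map. A cell of the second kind reveals much information about the nearest terminal. There are only $\ln k$ units of that information, and all the $\delta_i$ share them (Section 4).

**Conventions.** We may assume that $G$ is connected and $k\ge2$. Metrics may vanish on distinct points. We write $\lesssim$ for inequality up to an absolute constant, $\|\cdot\|$ for the Euclidean norm, and $\langle H,\delta\rangle=\sum_{\{a,b\}}H_{ab}\,\delta(a,b)$. With $n_0$ a large absolute constant, put
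$$n=\max(\ln k,n_0),\qquad \Lambda=\ln n,\qquad p=n^{1/7},\qquad m=\lceil\log_2p\rceil .$$

## 2. Reduction to local certificates

For a metric $\delta$ on $K$, let $\operatorname{val}(\delta)$ be the maximum of $\langle D,\delta\rangle$ over demands $D$ routable in $G$. Call $H$ *dominating* if $\langle H,\delta\rangle\ge\operatorname{val}(\delta)$ for every metric $\delta$.

By LP duality for concurrent flow, a dominating $H$ routes every demand that $G$ routes. If $H$, viewed as a demand, can also be routed in $G$ with congestion $q$, then it is a flow sparsifier of quality $q$.

Given lengths $\ell_e>0$, replace each edge by an interval of length $\ell_e$. Call the resulting metric space $(X,d)$. Let $\mathrm{vol}$ be the measure with density $c_e$ on edge $e$, so that $\mathrm{vol}(X)=\sum_ec_e\ell_e$.

A *path* is a finite concatenation of subintervals of edges, parametrized by arc length. For a Lipschitz map $F$, we write $F'$ for its derivative along edges, set to $0$ on the null set where it is undefined.

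The following duality is standard; compare [LM10, MM16].

**Lemma 1.** Suppose that $\sum_i\operatorname{val}(\delta_i)\le q\cdot\mathrm{vol}(X)$ for all positive lengths and all finite families of metrics with $\sum_i\delta_i\le d$ on $K$. Then $G$ has a flow sparsifier of quality $q$, computable in the time stated in Theorem 1.

*Proof.* The cone of metrics on $K$ has $2^{O(k^2\log k)}$ extreme rays $\delta^j$, which can be enumerated in that time. Since $\operatorname{val}$ is sublinear, $H$ is dominating if $\langle H,\delta^j\rangle\ge\operatorname{val}(\delta^j)$ for all $j$.

Minimize the congestion of $H$ in $G$ subject to these constraints. The dual LP maximizes $\sum_jy_j\operatorname{val}(\delta^j)$ over $y,\ell\ge0$, subject to $\sum_ec_e\ell_e\le1$ and to $\sum_jy_j\delta^j$ being at most the shortest-path metric of $\ell$. Increase all lengths by an arbitrarily small amount and apply the hypothesis to the metrics $y_j\delta^j$. The dual value is therefore at most $q$. ∎

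Fix the lengths. Let $t(x)$ be the terminal nearest to $x\in X$, with ties broken by a fixed order. Let $r_0$ be a quarter of the least distance between two terminals, and put $r(x)=\max(d(x,K),r_0)$. For $L\in2^{\mathbb Z}$, define
$$A_L=\{x\in X: L/4<r(x)\le L\}.$$
Finitely many of these sets are nonempty, and each point lies in exactly two.

Let $\rho,\eta\ge0$ be Borel functions on $A_L$. The pair $(\rho,\eta)$ *certifies $\delta$ on a path $\gamma$* from $x$ to $y$ if
$$\delta(t(x),t(y))\le\int_\gamma\rho+\eta(x)+\eta(y).$$
It is a *$u$-certificate for $\delta$* if this holds for every path in $A_L$ of length at most $u$.

**Lemma 2.**

(a) If $(\rho,\eta)$ certifies $\delta$ on all subpaths of $\gamma$ of length at most $u$, then $(\rho+2\eta/u,\eta)$ certifies $\delta$ on $\gamma$.

(b) If $(\rho_L,\eta_L)$ is an $L$-certificate for $\delta$ on $A_L$ for every $L$, then
$$\operatorname{val}(\delta)\le16\sum_L\int_{A_L}(\rho_L+\eta_L/L)\,d\mathrm{vol}.$$

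*Proof.* (a) Cut $\gamma$ at spacing $u$ with a uniformly random offset. Add the inequalities for the pieces and take expectations.

(b) Let $\gamma$ join terminals $a$ and $b$. Cut it at spacing $1/2$ in the parameter $\int ds/r$, with a uniformly random offset. On each piece, $r$ varies by a factor at most $\sqrt e<2$. So the piece lies in some $A_L$ and has length at most $L$.

The first and last pieces have length less than $r_0$, so each has the same value of $t$ at its two ends. Apply the certificates to the other pieces. Cut points have density $2/r<8/L$ on $A_L$, and each is an end of two pieces. Hence
$$\delta(a,b)\le\sum_L\int_\gamma \mathbf 1_{A_L}\,(\rho_L+16\eta_L/L).$$
Sum this over the paths of a feasible flow. ∎

## 3. Soft partitions and extensions

A *channel* on a set $Y$ is a map $\psi:Y\to\mathbb R_{\ge0}^{\Omega}$, with $\Omega$ finite and $\|\psi(y)\|=1$ for all $y$. On input $y$, it produces outcome $\omega$ with probability $\psi_\omega(y)^2$. The *cell* of $\omega$ is $\{y:\psi_\omega(y)>0\}$.

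Channels can be run adaptively for a bounded number of steps. Each channel is chosen from the previous outcomes and need only be defined on their common cell. The transcript is then the outcome of a single channel $\sigma$.

**Composition rule.** Fix $x,y$. Suppose that along every branch, the values $\|\psi(x)-\psi(y)\|^2$ sum to at most $\varepsilon$, counting the steps that both inputs can reach. Then $\|\sigma(x)-\sigma(y)\|^2\le\varepsilon$.

To see this, let the first step $\psi$ contribute $\varepsilon_1$, and let $\sigma^\omega$ be the continuation after outcome $\omega$. By induction,
$$\langle\sigma(x),\sigma(y)\rangle=\sum_\omega\psi_\omega(x)\psi_\omega(y)\langle\sigma^\omega(x),\sigma^\omega(y)\rangle\ge\Big(1-\frac{\varepsilon_1}2\Big)\Big(1-\frac{\varepsilon-\varepsilon_1}2\Big)\ge1-\frac\varepsilon2 .$$

We also use the elementary inequality
$$\Big\|\frac{v}{\|v\|}-\frac{v'}{\|v'\|}\Big\|\le\frac{2\|v-v'\|}{\|v\|}.\tag{1}$$

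The next lemma is the usual estimate for the Mazur map.

**Lemma 3 (selection).** Let $q\ge2$ and $\Delta>0$. Let $(h_j)$ be finitely many 1-Lipschitz functions on a metric space $(Y,\delta)$. Suppose that at every point, $\max_jh_j\ge\Delta$ and at most $e^q$ of the $h_j$ are positive. Then there is a $(7q/\Delta)$-Lipschitz channel that, on input $y$, outputs an index $j$ with $h_j(y)>0$.

*Proof.* Take $\psi_j$ proportional to $(h_j)_+^q$. Put $v=h(x)_+$ and $v'=h(y)_+$, and assume $A:=\|v\|_{2q}\ge\|v'\|_{2q}$. Note that $A\ge\Delta$.

By Hölder's inequality, the coordinatewise powers $v^{q-1}$ and $v'^{\,q-1}$ have Euclidean norm at most $\sqrt e\,A^{q-1}$. Hence $\|v^q-v'^{\,q}\|\le2\sqrt e\,qA^{q-1}\delta(x,y)$. Since $\|v^q\|=A^q$, inequality (1) finishes the proof. ∎

The next lemma is the source of the gain: shrinking weights by $e^{-N}$ costs only $\sqrt{pN}$. Its proof adapts the median mechanism of Roth and Roughgarden [RR10]. Square-root bounds for random partitions of subsets of $L_p$ appear in [NR25].

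**Lemma 4 (small diameter or small weight).** Let $N\ge p$ and $w>0$. Let $Y$ carry the metric $\delta(x,y)=\|f(x)-f(y)\|_\infty$, where $f$ has finitely many coordinates and each $f(y)$ has at most $e^p$ nonzero ones. Let $t:Y\to K$ satisfy
$$t(x)=t(y)\ \Longrightarrow\ \delta(x,y)\le\varepsilon:=w/(4m).$$
Let $\nu$ be positive weights on $K$, with total weight $\nu(K)$. For $S\subseteq Y$ put $\nu(S)=\sum_{a\in t(S)}\nu(a)$.

Then there is a $(C_0\sqrt{pN}/w)$-Lipschitz channel on $Y$ each of whose cells has diameter at most $w$ or weight at most $e^{-N}\nu(K)$. Here $C_0$ is an absolute constant.

*Proof.* We work in rounds. Let $S$ be the cell of the transcript so far. Stop if $\nu(S)\le e^{-N}\nu(K)$. Otherwise perform the following round.

*Medians.* For each $a\in t(S)$, pick $y_a\in S$ with $t(y_a)=a$. Let $\bar f_j$ be a $\nu$-weighted median of the values $f_j(y_a)$, chosen to be $0$ when possible. If $\bar f_j\ne0$, then $f_j(y_a)\neq0$ for more than half of the weight. So $\bar f$ has at most $2e^p$ nonzero coordinates.

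Let $\mathcal H$ consist of the functions $\pm(f_j-\bar f_j)$. At most $3e^p$ of them are positive at any point. Moreover $h(y)>\varepsilon$ implies $h(y_{t(y)})>0$, so
$$\nu(\{y\in S:h(y)>\varepsilon\})\le\nu(S)/2\qquad(h\in\mathcal H).\tag{2}$$

*Thresholds.* For $1\le s\le m$, put $\Delta_s=\frac{w}{100}\sqrt{2^s/p}$. Let $\theta_1=\varepsilon$ and $\theta_{s+1}=\theta_s+2\Delta_s+\varepsilon$. Then
$$\theta_m+2\Delta_m=m\varepsilon+2\sum_s\Delta_s<w/2 .$$

*Lists.* Put $\mathcal H_m=\mathcal H$. For $s<m$, start with $\mathcal H_s=\emptyset$, and add a function $h\in\mathcal H$ as long as there is one for which the set
$$\{y\in S:\ h(y)>\theta_{s+1},\ \text{ and }\ g(y)<\theta_s+2\Delta_s\text{ for all }g\in\mathcal H_s\}\tag{3}$$
has weight greater than $2^{-2^s}\nu(S)$. Points in sets (3) from different additions are more than $\varepsilon$ apart. These sets therefore have disjoint images under $t$, and so $|\mathcal H_s|\le2^{2^s}$.

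*The round.* For $s=1,2,\dots,m$, put $g_s=\max_{h\in\mathcal H_s}h$ and apply Lemma 3, with $q=2$ and $\Delta=\Delta_s/2$, to the two functions
$$g_s-\theta_s-\Delta_s\quad(\text{“high”}),\qquad \theta_s+2\Delta_s-g_s\quad(\text{“low”}).$$
An empty list always gives “low”.

If all $m$ outcomes are low, then $\|f(y)-\bar f\|_\infty<w/2$ on the resulting cell. That cell has diameter at most $w$, and we stop.

Otherwise, at the first high outcome $s$, apply Lemma 3 to the functions $h-\theta_s$ for $h\in\mathcal H_s$, with $q=2^{s+1}$ and $\Delta=\Delta_s$. For $s=m$ this is allowed because $3e^p\le e^{2p}$. This ends the round. The new cell has weight at most $2^{-2^{s-1}}\nu(S)$. For $s=1$ this is (2), and for $s>1$ it is the stopping condition for $\mathcal H_{s-1}$.

*Cost.* In a round ending at level $s$, the squared Lipschitz constants sum to
$$O\Big(\sum_{s'\le s}\Delta_{s'}^{-2}+4^s\Delta_s^{-2}\Big)=O(2^sp/w^2).$$
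Along any branch, the numbers $2^{s-1}$ for all rounds except the last sum to at most $N/\ln2$. The last round has $2^s\le2p\le2N$. The total is $O(pN/w^2)$, and the composition rule finishes the proof. ∎

We need a single map that satisfies both a Hölder bound as in Minty [Mi70] and a Lipschitz bound as in Johnson and Lindenstrauss [JL84]. Adding an entropy term to the classical variational argument gives both.

**Lemma 5 (extension).** Let $\kappa,L>0$, and let $\Phi:K\to\mathbb R^\Omega$ satisfy $\|\Phi(a)-\Phi(b)\|^2\le\kappa\,d(a,b)$. Then there is a map $\tilde\Phi:X\to\operatorname{conv}\Phi(K)$ such that, for all $x,y\in X$ and $a\in K$,
$$\|\tilde\Phi(x)-\Phi(a)\|^2\le\kappa\,(d(x,a)+L),$$
$$\|\tilde\Phi(x)-\tilde\Phi(y)\|^2\le\kappa\min\Big(d(x,y),\frac nL\,d(x,y)^2\Big).$$

*Proof.* Rescale so that $\kappa=1$, and put $\tau=L/n$. For a probability vector $\alpha$ on $K$, let
$$V(\alpha)=\tfrac12\sum_{a,b}\alpha_a\alpha_b\|\Phi(a)-\Phi(b)\|^2 .$$
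The triangle inequality gives $V(\alpha)\le\sum_a\alpha_ad(x,a)$ for every $x$.

Let $\alpha^x$ minimize $\sum_a\alpha_ad(x,a)-V(\alpha)+\tau\sum_a\alpha_a\ln\alpha_a$, and put $\tilde\Phi(x)=\sum_a\alpha^x_a\Phi(a)$. The entropy term forces $\alpha_a^x>0$ for all $a$. The first-order condition says that
$$d(x,a)-\|\Phi(a)-\tilde\Phi(x)\|^2+\tau\ln\alpha_a^x\tag{4}$$
does not depend on $a$. Its average under $\alpha^x$ is at least $-\tau\ln k\ge-L$. Since $\ln\alpha^x_a\le0$, the first bound follows.

Now subtract (4) at $y$ from (4) at $x$, multiply by $\alpha^x_a-\alpha^y_a$, and sum over $a$. With $\beta=\|\alpha^x-\alpha^y\|_1\le2$, this gives
$$2\|\tilde\Phi(x)-\tilde\Phi(y)\|^2+\tau\sum_a(\alpha_a^x-\alpha_a^y)\ln\frac{\alpha^x_a}{\alpha^y_a}\le\beta\,d(x,y).$$
By Pinsker's inequality, the sum is at least $\beta^2$. Finally, $\beta d-\tau\beta^2\le\min(2d,d^2/(4\tau))$. ∎

A standard chaining argument lets us average certificates over a slowly varying channel.

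**Lemma 6 (averaging).** Let $\sigma$ be a channel on $A_L$. Suppose that $\|\sigma(x)-\sigma(y)\|\le\varepsilon_j$ whenever $d(x,y)\le2^{-j}u$, where $\sum_{j\ge0}2^{j/2}\varepsilon_j\le\frac12$.

Let $\gamma$ be a path in $A_L$ of length at most $u$. Let nonnegative pairs $(\rho^\omega,\eta^\omega)$ be given, and suppose that $(\rho^\omega,\eta^\omega)$ certifies $\delta$ on $\gamma$ whenever the cell of $\omega$ contains $\gamma$. Then the *$\sigma$-average*
$$\Big(4\sum_\omega\sigma_\omega^2\rho^\omega,\ \ 4\sum_\omega\sigma_\omega^2\eta^\omega\Big)$$
certifies $\delta$ on $\gamma$.

*Proof.* Let $x$ be the start of $\gamma$, and put $v_\omega=\min_{z\in\gamma}\sigma_\omega(z)$. Divide $\gamma$ into $2^j$ equal parts. Let $I_{j,\omega}$ be the largest absolute increment of $\sigma_\omega$ between the two ends of a part. Then $\|I_j\|^2\le2^j\varepsilon_j^2$.

By binary expansion and continuity, $0\le\sigma_\omega(x)-v_\omega\le\sum_jI_{j,\omega}$. Hence $\|\sigma(x)-v\|\le\frac12$, and so $\sum_\omega v_\omega^2\ge\frac14$. Multiply the inequality for $\omega$ by $4v_\omega^2$ and sum, using $v_\omega\le\sigma_\omega$ on $\gamma$. ∎

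## 4. Metrics with few coordinates

In this section and the next, fix $L$ and put $u=n^{-4/7}L$.

**Proposition 7.** Let $(\delta_i)$ be finitely many metrics on $K$ with $\sum_i\delta_i\le d$. Suppose that $\delta_i(a,b)=\|f_i(a)-f_i(b)\|_\infty$, where each $f_i$ has at most $e^p$ coordinates. Then the $\delta_i$ have $u$-certificates $(\rho_i,\eta_i)$ with
$$\sum_i(\rho_i+\eta_i/u)\lesssim\Lambda n^{6/7}\qquad\text{at every point of }A_L .$$

*Proof.* Put
$$N=\Lambda^2n^{3/7},\qquad B=C_0\sqrt{pN}=C_0\Lambda n^{2/7}.$$
Consider the finitely many pairs $(i,w)$ such that $w\in2^{\mathbb Z}$ and $w<\delta_i(a,b)\le2w$ for some $a,b$. Let $C_1$ be a large absolute constant, fixed in Step 4. Choose a positive integer $T$ so large that
$$W:=C_1Bu\Lambda^2\,T\ \ge\ 2\sum_{(i,w)}w .$$
Put $\kappa=6B/W$.

**Step 1: one channel for all the metrics.** Fix positive weights $\nu$ on $K$. Let $\varphi_{i,w}$ be the channel of Lemma 4 for $Y=K$, the identity map, the metric $\delta_i$ and the diameter $w$. Define a channel on $K$ by
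$$\Phi^\nu(a)=\Big(\sqrt{1-\textstyle\sum_{(i,w)}w/W},\ \ \big(\sqrt{w/W}\,\varphi_{i,w}(a)\big)_{(i,w)}\Big).$$
Summing geometric series in $w$ gives
$$\|\Phi^\nu(a)-\Phi^\nu(b)\|^2\le\frac1W\sum_{(i,w)}\min\Big(2w,\frac{B^2\delta_i(a,b)^2}{w}\Big)\le\kappa\,d(a,b).$$

Extend $\Phi^\nu$ by Lemma 5. The extension is nonnegative, and its first coordinate is at least $1/\sqrt2$. Normalize it to obtain a channel $\Psi^\nu$ on $X$. By (1),
$$\|\Psi^\nu(x)-\Psi^\nu(y)\|^2\le8\kappa\min\Big(d(x,y),\frac nLd(x,y)^2\Big),\tag{5}$$
$$\|\Psi^\nu(x)-\Phi^\nu(t(x))\|^2\le8\kappa L\qquad(x\in A_L).\tag{6}$$

Call an outcome in block $(i,w)$ *wide* if its $\Phi^\nu$-cell, a subset of $K$, has $\delta_i$-diameter greater than $w$. By Lemma 4, such a cell has weight at most $e^{-N}\nu(K)$. Let $\Pi^\nu$ be the projection onto the wide coordinates.

**Step 2: certificates for fixed $\nu$.** We drop the superscript $\nu$ from $\Phi,\Psi,\Pi$ in this step. A subscript $i$ denotes restriction to the blocks $(i,\cdot)$.

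Suppose $w<\delta_i(a,b)\le2w$. Any outcome of $\varphi_{i,w}$ that is possible at both $a$ and $b$ is wide. Block $(i,w)$ of $\Phi(a)$ has squared norm $w/W$. Therefore
$$\delta_i(a,b)\le2w\le2W\big(\|\Phi_i(a)-\Phi_i(b)\|^2+\|\Pi\Phi_i(a)\|^2\big).\tag{7}$$

Put $E_i(x)=\|\Psi_i(x)-\Phi_i(t(x))\|^2$. For a path $\gamma$ from $x$ to $y$ of length at most $u$, Cauchy–Schwarz gives
$$\|\Phi_i(t(x))-\Phi_i(t(y))\|^2\le3E_i(x)+3E_i(y)+3u\int_\gamma\|\Psi_i'\|^2 .$$
Also $\|\Pi\Phi_i(t(x))\|^2\le2E_i(x)+2\|\Pi\Psi_i(x)\|^2$. By (7), the functions
$$\rho_i^\nu=6Wu\,\|\Psi_i'\|^2,\qquad\eta_i^\nu=10W\big(E_i+\|\Pi\Psi_i\|^2\big)$$
form a $u$-certificate for $\delta_i$. By (5) and (6),
$$\sum_i\rho_i^\nu\lesssim\frac{Bun}{L},\qquad\sum_i\eta_i^\nu(x)\lesssim BL+W\|\Pi^\nu\Psi^\nu(x)\|^2.\tag{8}$$
The quantity $\|\Pi^\nu\Psi^\nu(x)\|^2$ is the probability of a wide outcome on input $x$.

**Step 3: making wide outcomes rare.** We update $\nu$ multiplicatively, in the spirit of [HR10]. On input $x\in A_L$, start with $\nu_0\equiv1$. For $j=0,\dots,T-1$, draw an outcome from $\Psi^{\nu_j}(x)$. If it is wide, obtain $\nu_{j+1}$ by multiplying the weights in its $\Phi^{\nu_j}$-cell by $e^N$. Otherwise put $\nu_{j+1}=\nu_j$. Thus $\nu_j$ is determined by the first $j$ outcomes.

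Let $Z$ count the wide outcomes, and let $Z'$ count the outcomes whose $\Phi^{\nu_j}$-cell does not contain $t(x)$. Each update at most doubles the total weight. Hence
$$e^{N(Z-Z')}\le\nu_T(t(x))\le\nu_T(K)\le k\,2^Z ,$$
and so $Z\le2n/N+2Z'$.

The outcomes counted by $Z'$ are coordinates where $\Phi^{\nu_j}(t(x))$ vanishes. By (6), they have total probability at most $8\kappa L$ in each round. Therefore
$$\frac WT\sum_{j<T}\mathbb E\,\|\Pi^{\nu_j}\Psi^{\nu_j}(x)\|^2=\frac WT\,\mathbb EZ\le\frac{2C_1nBu\Lambda^2}{N}+96BL.\tag{9}$$

**Step 4: averaging.** Let $\sigma$ be the channel that picks $j\in\{0,\dots,T-1\}$ uniformly and outputs $j$ together with the first $j$ outcomes. By (5) and the composition rule, $d(x,y)\le2^{-s}u$ implies
$$\|\sigma(x)-\sigma(y)\|^2\le\varepsilon_s^2:=\frac{48}{C_1\Lambda^2}\min(2^{-s},n4^{-s}).$$
Since $\sum_{s\ge0}\min(1,\sqrt n\,2^{-s/2})\lesssim\Lambda$, Lemma 6 applies once $C_1$ is a large enough constant.

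Let $(\rho_i,\eta_i)$ be the $\sigma$-average of the certificates $(\rho_i^{\nu_j},\eta_i^{\nu_j})$. It is a $u$-certificate for $\delta_i$. By (8) and (9),
$$\sum_i\Big(\rho_i+\frac{\eta_i}u\Big)\lesssim B\Big(\frac{un}L+\frac Lu+\frac{n\Lambda^2}N\Big)=B\big(n^{3/7}+2n^{4/7}\big)\lesssim\Lambda n^{6/7}.\qquad∎$$

## 5. Arbitrary metrics: proof of Theorem 1

We use a sparse partition of the terminals. Such partitions go back to Awerbuch and Peleg [AP90]. The proof below uses the exponential shifts of Miller, Peng and Xu [MPX13], as in Filtser [Fi20].

**Lemma 8.** For every $R>0$ there is a map $o:K\to K$ such that $d(a,o(a))\lesssim nR/p$ for all $a$, and $o$ takes at most $e^p$ values on each ball of radius $R$ in $K$.

*Proof.* Let $(\beta_b)_{b\in K}$ be independent exponential variables of rate $\lambda=p/(4R)$. The *score* of $b$ at $a$ is $\beta_b-d(a,b)$. Let $o(a)$ be the terminal with the best score at $a$. Then $d(a,o(a))\le\max_b\beta_b$, which is at most $(n+2)/\lambda$ with probability at least $1-e^{-2}$.

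If $d(a,a')\le R$, then the score of $o(a')$ at $a$ is within $2R$ of the best score. Put $M=\lfloor e^p\rfloor$; we may assume $k>M$. Condition on the identity and value of the $(M+1)$st score at $a$, and on which $M$ scores exceed it. By memorylessness, each of these independently exceeds it by more than $2R$ with probability at least $e^{-p/2}$.

So the ball around $a$ sees more than $M$ values with probability at most $(1-e^{-p/2})^M$. This is at most $1/(2k)$ when $n_0$ is large. A union bound finishes the proof. ∎

For any metric $\delta$ and terminals $a,a',b$, the triangle inequality gives
$$\delta(a,a')\le|\delta(b,a)-\delta(b,a')|+2\delta(b,a).\tag{10}$$
We now localize so that few choices of $b$ are needed.

**Proposition 9.** Any finitely many metrics $\delta_i$ on $K$ with $\sum_i\delta_i\le d$ have $L$-certificates with $\sum_i(\rho_i+\eta_i/L)\lesssim\Lambda n^{6/7}$ at every point of $A_L$.

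*Proof.* Put $w=8mL$, and take $o$ from Lemma 8 with $R=w+4L$. For $x\in A_L$ and $b\in o(K)$, define
$$f_b(x)=\big(w+3L-d(x,o^{-1}(b))\big)_+ .$$
The map $f$ is 1-Lipschitz into $\ell_\infty$. If $f_b(x)>0$, then $o^{-1}(b)$ meets the ball of radius $R$ around $t(x)$. So $f(x)$ has at most $e^p$ nonzero coordinates. Points of $A_L$ with the same nearest terminal are at distance at most $2L=w/(4m)$.

Apply Lemma 4 with $Y=A_L$, $\nu\equiv1$ and $N=n+1$, and call the resulting channel $\sigma$. A nonempty cell has weight at least $1>e^{-N}k$, so its image under $f$ has diameter at most $w$. Since $\sqrt{pn}=L/u$, the Lipschitz constant of $\sigma$ is $O(1/(mu))$. Thus $\sigma$ satisfies the hypothesis of Lemma 6 when $n_0$ is large.

For each outcome $\omega$ with a nonempty cell, let $J_\omega$ be the set of $b$ such that $f_b>0$ throughout that cell. Then $|J_\omega|\le e^p$. Define
$$\delta_i^\omega(a,a')=\max_{b\in J_\omega}|\delta_i(b,a)-\delta_i(b,a')|\ \le\ \delta_i(a,a'),$$
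with an empty maximum equal to $0$. Apply Proposition 7 to the family $(\delta_i^\omega)_i$, separately for each $\omega$. Let $(\bar\rho_i,\bar\eta_i)$ be the $\sigma$-average of the resulting certificates. Then
$$\sum_i(\bar\rho_i+\bar\eta_i/u)\lesssim\Lambda n^{6/7}.\tag{11}$$

Let $\gamma$ be a path in $A_L$ of length at most $L$ starting at $x$, and put $b=o(t(x))$. Every $z\in\gamma$ is within $2L$ of $t(x)$, so $f_b(z)\ge w+L$. Hence $b\in J_\omega$ whenever the cell of $\omega$ meets $\gamma$.

By Lemma 6, $(\bar\rho_i,\bar\eta_i)$ therefore certifies the metric $|\delta_i(b,a)-\delta_i(b,a')|$ on every subpath of $\gamma$ of length at most $u$. Lemma 2(a) and (10) show that
$$\rho_i=\bar\rho_i+2\bar\eta_i/u,\qquad\eta_i(z)=\bar\eta_i(z)+2\delta_i\big(o(t(z)),t(z)\big)$$
certifies $\delta_i$ on $\gamma$. This pair does not depend on $\gamma$, so it is an $L$-certificate. Finally, for every terminal $a$,
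$$\sum_i\delta_i(o(a),a)\le d(o(a),a)\lesssim nR/p\lesssim\Lambda n^{6/7}L .$$
Together with (11), this proves the proposition. ∎

**Proof of Theorem 1.** Apply Proposition 9 at every scale $L$, and then Lemma 2(b) to each $\delta_i$. Each point lies in two of the sets $A_L$, so
$$\sum_i\operatorname{val}(\delta_i)\lesssim\Lambda n^{6/7}\,\mathrm{vol}(X).$$
Lemma 1 completes the proof. ∎

## 6. Polynomial time: proof of Theorem 2

The proof above adapts to the metrics $\delta_i$. We now build $H$ from the lengths alone. Put $u_0=L/\sqrt n$. For $f:K\to\mathbb R$, write $\delta_f(a,b)=|f(a)-f(b)|$.

**Lemma 10.** Suppose the closure of $A_L$ is subdivided into intervals, with $t$ constant on the interior of each. Let $\mu$ be a measure with constant density on each interval. In polynomial time one can compute capacities $H\ge0$ with $\langle H,d\rangle\lesssim\sqrt n\,\mu(A_L)$ and the following property. For every $f:K\to\mathbb R$ there is a Lipschitz function $F$ on $A_L$ with
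$$\int\big(|F'|+|F-f\circ t|/u_0\big)\,d\mu\le\langle H,\delta_f\rangle .$$

*Proof.* Let $\mathcal E(f)$ be the minimum of
$$\int\big(h'^2+(h-f\circ t)^2/u_0^2\big)\,d\mu$$
over continuous functions $h$ that are linear on each interval. This is a positive semidefinite quadratic form in $f$. It vanishes on constants and can be computed by Gaussian elimination.

Consider the semidefinite program
$$\min\ \langle H^0,d\rangle\quad\text{subject to}\quad H^0\ge0,\qquad\sum_{\{a,b\}}H^0_{ab}(f(a)-f(b))^2\ge\mathcal E(f)\ \text{ for all }f .$$
It is strictly feasible modulo constants. By duality, its value is the maximum of $\sum_\omega\mathcal E(\Phi_\omega)$ over maps $\Phi$ with $\|\Phi(a)-\Phi(b)\|^2\le d(a,b)$.

Extend such a $\Phi$ by Lemma 5, and interpolate linearly between the ends of each interval. This bounds the value by
$$(n/L+2L/u_0^2)\,\mu(A_L)=3n\,\mu(A_L)/L .$$
Compute a feasible $H^0$ of cost at most twice this bound, and put $H=6u_0H^0$. Then $\langle H,d\rangle\lesssim\sqrt n\,\mu(A_L)$.

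We pass from squares to absolute values by the de-Höldering idea of [Na26]. First let $f$ be $\{0,1\}$-valued. Take its minimizer $h$, truncate it to $[0,1]$, and put $F=3h^2-2h^3$. Then
$$|F'|\le6\,|h-f\circ t|\,|h'|,\qquad|F-f\circ t|\le3(h-f\circ t)^2 .$$
So the required integral is at most $6u_0\mathcal E(f)\le\langle H,\delta_f\rangle$.

A general $f$ is a constant plus a nonnegative combination of indicators of nested sets, and $\delta_f$ is the same combination of their cut metrics. Take the corresponding combination of the functions $F$. ∎

Note that $(|F'|,|F-f\circ t|)$ certifies $\delta_f$ on every path in $A_L$.

**Lemma 11.** Given positive rational lengths, one can compute in polynomial time a dominating $H$ with $\langle H,d\rangle\lesssim(n/\Lambda^2)\,\mathrm{vol}(X)$.

*Proof.* Fix $L$. Consider a value $u=2^{-j}L$ with $0\le j\le\frac12\log_2n$, so that $u_0\le u\le L$. Put $\lambda=\Lambda/(8u)$ and
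$$\pi_z(b)=\frac{e^{-\lambda d(z,b)}}{Z_z(\lambda)},\qquad Z_z(\lambda)=\sum_{b\in K}e^{-\lambda d(z,b)} .$$
If $d(x,z)\le u$, then $\pi_x(b)\le e^{2\lambda u}\pi_z(b)=n^{1/4}\pi_z(b)$.

Each edge meets $A_L$ in total length at most $2L$. Subdivide the closure of $A_L$ into polynomially many intervals of length at most $1/\lambda$, with $t$ constant on each interior. On each interval, $\pi_z(b)$ varies by a factor at most $e^2$. Rounding its maximum up to a multiple of $1/k$ gives measures $\mu_b$ of piecewise constant density with
$$d\mu_b(z)\ge\pi_z(b)\,d\mathrm{vol}(z),\qquad\sum_b\mu_b(A_L)\lesssim\mathrm{vol}(A_L).$$

Let $H_b$ be given by Lemma 10 for $\mu_b$. Define capacities $H^{L,u}$ by
$$\langle H^{L,u},\delta\rangle=n^{1/4}\sum_b\langle H_b,\delta\rangle+\frac2u\int_{A_L}\sum_b\pi_z(b)\,\delta(b,t(z))\,d\mathrm{vol}(z).$$
The capacities in the second term can be rounded up to polynomial precision at negligible cost.

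*Domination.* Given a metric $\delta$, let $F_b$ be the function from Lemma 10 for $\mu_b$ and $f=\delta(b,\cdot)$. Put
$$\rho(z)=n^{1/4}\sum_b\pi_z(b)\,|F_b'(z)|,$$
$$\eta(z)=\sum_b\pi_z(b)\Big(2\delta(b,t(z))+n^{1/4}\big|F_b(z)-\delta(b,t(z))\big|\Big).$$
For a path from $x$ to $y$ of length at most $u$, average (10) over $b\sim\pi_x$, with $a=t(x)$ and $a'=t(y)$. This shows that $(\rho,\eta)$ is a $u$-certificate for $\delta$. Since $u\ge u_0$ and $\delta_{\delta(b,\cdot)}\le\delta$,
$$\int_{A_L}(\rho+\eta/u)\,d\mathrm{vol}\le\langle H^{L,u},\delta\rangle .$$
By both parts of Lemma 2, $H=48\sum_LH^{L,u(L)}$ is dominating for any choices $u(L)$. The number of nonempty sets $A_L$ is polynomial in the input size.

*Cost.* Put $M_z(\lambda)=\sum_b\pi_z(b)d(z,b)$. Since $d(b,t(z))\le2d(z,b)$,
$$\langle H^{L,u},d\rangle\lesssim\int_{A_L}\Big(n^{3/4}+\frac{\lambda M_z(\lambda)}{\Lambda}\Big)\,d\mathrm{vol}(z).$$

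We average over scales, as in [FHRT03]. The function $\ln Z_z$ is convex with derivative $-M_z$. Hence
$$\tfrac12\lambda M_z(\lambda)\le\ln Z_z(\lambda/2)-\ln Z_z(\lambda).$$
These bounds telescope over the choices of $u$. As $e^{-\lambda L}\le Z_z(\lambda)\le k$, their sum is at most $n+\Lambda\sqrt n\lesssim n$. There are $\Omega(\Lambda)$ choices of $u$. The cheapest therefore has
$$\langle H^{L,u},d\rangle\lesssim(n^{3/4}+n/\Lambda^2)\,\mathrm{vol}(A_L).$$
Take it as $u(L)$ and sum over $L$. ∎

**Proof of Theorem 2.** We use Khandekar's multiplicative-weights theorem, as stated in [EGK+, Theorem 3.2]. Let $(g_e)_{e\in E}$ be nonnegative continuous convex functions on a convex set. Suppose an oracle, given any probability vector $(x_e)$, finds a point with $\sum_ex_eg_e\le q$. Then $O(|E|\log|E|)$ oracle calls yield a point with $\max_eg_e\le2q$.

Take the convex set of multicommodity flows in $G$ whose demand graph $H$ is dominating, and let $g_e$ be the congestion of edge $e$. Given $x$, put $\ell_e=(x_e+1/|E|)/c_e$, so that $\mathrm{vol}(X)=2$. Route the graph $H$ of Lemma 11 along shortest paths. Then
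$$\sum_ex_eg_e\le\langle H,d\rangle\lesssim n/\Lambda^2 .$$
This gives the claimed flow sparsifier.

For cut sparsifiers, require domination only for the metrics $\delta_{\mathbf 1_S}$ with $S\subseteq K$. By max-flow min-cut, $\operatorname{val}(\delta_{\mathbf 1_S})$ is the minimum cut in $G$ between $S$ and $K\setminus S$. Let $H_L$ be given by Lemma 10 with $\mu=\mathrm{vol}$ on $A_L$. By Lemma 2(b), $H=16\sum_LH_L$ dominates these metrics, and $\langle H,d\rangle\lesssim\sqrt n\,\mathrm{vol}(X)$.

The same oracle argument now gives an $H$ whose cuts are at least the corresponding minimum cuts of $G$, and which routes in $G$ with congestion $O(\sqrt n)$. The routing bounds each cut of $H$ by $O(\sqrt{\log k})$ times that minimum cut. ∎
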